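\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{claimproof}{\noindent\emph{Proof of Claim.}}{\hfill$\triangleleft$\medskip}

\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\tpi}[1]{\mathsf{tree}\textnormal{-}\pi_{#1}}
\newcommand{\pr}{\mathsf{pr}}
\newcommand{\depth}{\mathsf{depth}}
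\newcommand{\Tab}{\mathsf{Tab}}
\newcommand{\wei}{\mathfrak{w}}
\newcommand{\MWIS}{\textnormal{\textsc{MWIS}}}
\newcommand{\MWIF}{\textnormal{\textsc{Max Weight Induced Forest}}}
\newcommand{\cmso}{\ensuremath{\mathsf{CMSO}_2}}

\title{Tree decompositions meet induced paths:\\ beyond induced matching treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph has \emph{induced $P_t$-packing treewidth} at most $k$ if it has a tree decomposition in which no bag meets $k+1$ pairwise anticomplete induced $t$-vertex paths. The case $t=2$ is induced matching treewidth. When that parameter is bounded, \MWIF{} is solvable in polynomial time by a theorem of Lima et al.\ [ESA 2024]. Bodlaender, Fomin, and Korhonen [SODA 2026] extended this to finding a maximum-weight induced subgraph of bounded treewidth with a given \cmso{} property. For general $t$, Nikabadi and Rz\k{a}\.zewski recently gave a quasipolynomial-time algorithm.

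We prove that all these problems are solvable in polynomial time for every fixed $t$ and $k$. No decomposition is needed in the input. The range of the theorem is best possible: unless $\mathsf{P}=\mathsf{NP}$, \MWIF{} is polynomial-time solvable for bounded induced $H$-packing treewidth exactly when every component of $H$ is a path.

The proof shows that every family of small vertex sets either has many pairwise anticomplete members, or is hit by a set that almost avoids the solution and belongs to an explicit family of polynomial size.
\end{abstract}

\section{Introduction}

Dynamic programming on a tree decomposition does not always need small bags. It is often enough that an optimal solution can interact with a bag in only a few ways. Two width parameters introduced by Yolov~\cite{Yolov} make use of this. The \emph{tree-independence number}, found independently by Dallard, Milani\v{c}, and \v{S}torgel~\cite{DMS}, bounds the size of an independent set inside a bag. The more general \emph{induced matching treewidth} bounds the size of an induced matching each of whose edges meets a given bag.

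Yolov solved \textsc{Max Weight Independent Set} in polynomial time when either parameter is bounded. The starting point of this paper is the following result of Lima, Milani\v{c}, Mur\v{s}i\v{c}, Okrasa, Rz\k{a}\.zewski, and \v{S}torgel about the complement of \textsc{Min Weight Feedback Vertex Set}.

\begin{theorem}[Lima et al.~\cite{Lima}]\label{thm:lima}
For fixed $k$, \MWIF{} is solvable in time $n^{\Oh(k)}$ on $n$-vertex graphs of induced matching treewidth at most $k$.
\end{theorem}

They conjectured polynomial-time solvability also for the next problem, which goes back to Fomin, Todinca, and Villanger~\cite{FTV}. Here $r$ is a fixed integer and $\psi$ is a fixed sentence of counting monadic second-order logic (\cmso).

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
$(r,\psi)$-\MWIS\\[2pt]
\emph{Input:} A graph $G$ and weights $\wei\colon V(G)\to\mathbb{Q}_+$.\\
\emph{Task:} Among the sets $F\subseteq V(G)$ with $\tw(G[F])\le r$ and $G[F]\models\psi$, find one of maximum weight, or report that there is none.
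\end{minipage}}
\end{center}

Independent sets and induced forests correspond to $r=0$ and $r=1$. The conjecture was proved by Bodlaender, Fomin, and Korhonen~\cite{BFK}, with running time $f(k,r,\psi)\cdot n^{\Oh(kr^2)}$. They asked what happens when the edges of the matching are replaced by three-vertex paths or by cycles.

Nikabadi and Rz\k{a}\.zewski~\cite{NR1} developed this question into a general framework. Let $\cH$ be a family of graphs. For a tree decomposition $\cT$ of $G$, let $\pi_\cH(\cT)$ be the largest number of pairwise anticomplete induced copies of members of $\cH$ that all meet one bag. The \emph{induced $\cH$-packing treewidth} $\tpi{\cH}(G)$ is the minimum of $\pi_\cH(\cT)$ over all $\cT$. We write $H$ for $\{H\}$, and $P_t$ for the path on $t$ vertices. Thus $\tpi{P_1}$ is the tree-independence number and $\tpi{P_2}$ is induced matching treewidth.

The classes of bounded $\tpi{P_t}$ grow with $t$. Already the graphs with $\tpi{P_t}(G)=0$ are all the $P_t$-free graphs. For these, $(r,\psi)$-\MWIS{} was solved in quasipolynomial time by Gartland et al.~\cite{GLPPR}, and in polynomial time for $t\le6$ by Abrishami et al.~\cite{ACPRS} and Chudnovsky et al.~\cite{CMPPR}.

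The closest earlier work is~\cite{NR4}. There, Nikabadi and Rz\k{a}\.zewski solve $(r,\psi)$-\MWIS{} in \emph{quasipolynomial} time on graphs of bounded $\tpi{P_t}$, for every $t$. Their algorithm also covers a more general parameter based on branch decompositions. They further show that among connected graphs only paths can lead to tractability.

\begin{theorem}[{\cite[Theorem 1.1]{NR4}}]\label{thm:hard}
If $\cH$ is a family of connected graphs that contains no path, then \textnormal{\textsc{Max Independent Set}} is $\mathsf{NP}$-hard on graphs $G$ with $\tpi{\cH}(G)\le2$.
\end{theorem}

Our goal is to obtain polynomial time on the whole tractable side of this boundary.

\section{Overview of our results}

\subsection{Solving \texorpdfstring{$(r,\psi)$}{(r,psi)}-MWIS for all paths}

Our main result extends Theorem~\ref{thm:lima}, and its generalization in~\cite{BFK}, from $t=2$ to every $t$.

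\begin{theorem}\label{thm:main}
For all fixed $k,t,r$ and every fixed \cmso{} sentence $\psi$, the $(r,\psi)$-\MWIS{} problem can be solved in polynomial time on graphs $G$ with $\tpi{P_t}(G)\le k$. In particular, so can \MWIF.
\end{theorem}

The algorithm is deterministic and receives only $G$ and $\wei$. The degree of the polynomial comes from a compactness argument, and we give no explicit bound on it. So for $t=2$ we do not improve the running times of~\cite{Lima,BFK}.

Let us sketch the proof. Let $F$ be an optimal solution. We consider the sets that can be built from single vertices, bags, and initial segments of a vertex order by a constant number of Boolean operations and neighborhoods. There are polynomially many of them. Call a set \emph{cheap} if it lies in such a set that has only constantly many vertices of $F$. The algorithm can afford to guess a cheap set and delete it.

The core of the proof is that a set which is not cheap has two anticomplete subsets which are not cheap (Lemma~\ref{lem:nocoherent}). To see the idea, let $F$ be independent, and let $Y$ be a clique that is not cheap. Split a bag containing $Y$ into two parts $R$ and $Q$, each holding an expensive part of $Y$. For $y\in Y\cap Q$, the set $N(y)\cap R$ has a short description and is not cheap, so it meets $F$. Choose $y$ with the fewest neighbors in $F\cap R$. Then $R\setminus N(y)$ contains no vertex of $Y$, yet it dominates almost all of $Y\cap Q$. An initial segment of this set splits $Y\cap Q$ into two expensive parts again, and repetition produces a long induced path in the bag. The step can fail, but every failure adds two vertices to a second induced path.

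From this we derive two tools. First, the induced $P_t$'s that meet a given bag have a cheap hitting set. Second, once this set is deleted, an expensive boundary always has two vertices that can be separated cheaply. The new boundary vertices start shorter induced paths than the old ones, so boundaries stay cheap however long we keep decomposing. Dynamic programming then finds $F$.

Several ingredients have earlier sources. Sets that contain a separator and few solution vertices are the \emph{containers} of Abrishami et al.~\cite{ACPRS}, and our dynamic programming follows their scheme of repeated updates with lexicographic tie-breaking. The two tools are analogues of lemmas of Hajebi and Spirkl~\cite{HS} for graphs with no large induced biclique, in which cheap sets are replaced by sets of bounded independence number. Those lemmas were applied to $\tpi{P_t}$ in~\cite{NR2}. Building paths in layers when there is no large anticomplete pair descends from Gy\'arf\'as~\cite{Gyarfas} and Bousquet, Lagoutte, and Thomass\'e~\cite{BLT2}. Subadditive measures were used for this purpose by Liebenau et al.~\cite{LPSS}. Duality and VC-dimension were combined in~\cite{BLT1} to separate cliques from independent sets.

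\subsection{A dichotomy}

Together with known hardness results, Theorem~\ref{thm:main} determines which patterns can replace the edge in Theorem~\ref{thm:lima}. A \emph{linear forest} is a graph whose components are paths.

\begin{corollary}\label{cor:dichotomy}
Let $\cH$ be a family of non-null graphs that either has one member or consists of connected graphs. If $\cH$ contains a linear forest, then $(r,\psi)$-\MWIS{} is solvable in polynomial time on graphs with $\tpi{\cH}(G)\le k$, for all fixed $k,r,\psi$. Otherwise, \MWIF{} is $\mathsf{NP}$-hard on graphs with $\tpi{\cH}(G)\le2$.
\end{corollary}

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} fixes notation and basic facts. Section~\ref{sec:algo} proves Theorem~\ref{thm:main} from the two tools, and Section~\ref{sec:tools} proves the tools. Section~\ref{sec:conseq} derives Corollary~\ref{cor:dichotomy} and one further consequence. Open problems are in Section~\ref{sec:conclusion}.

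\section{Preliminaries}\label{sec:prelim}

We write $[m]=\{1,\dots,m\}$. For $X\subseteq V(G)$, the set $N(X)$ consists of the vertices outside $X$ with a neighbor in $X$, and $N[X]=X\cup N(X)$. We say that $X$ is \emph{adjacent} to $v$ if $v\in N(X)$. Two sets are \emph{anticomplete} if they are disjoint and no edge joins them. We identify induced subgraphs with their vertex sets. A graph is \emph{$H$-free} if it has no induced copy of $H$. A subdivision is \emph{proper} if every edge is subdivided at least once.

\paragraph{Tree decompositions.}
We write a tree decomposition as $\cT=(T,\{X_s\}_{s\in V(T)})$. If $T$ is rooted, $V_s$ denotes the union of the bags in the subtree rooted at $s$. Since $\tpi{P_2}(G)\le\tpi{P_1}(G)$, we assume throughout that $t\ge2$ and $k\ge1$.

Dallard et al.~\cite{DFGKM} proved that for fixed $k$, given a graph of tree-independence number at most $k$, one can find in polynomial time a tree decomposition whose bags have independence number at most $8k$. Yolov's reduction for $t=2$ carries this over to all paths.

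\begin{lemma}\label{lem:approx}
Fix $k$ and $t$. Given $G$ with $\tpi{P_t}(G)\le k$, we can compute in polynomial time a tree decomposition $\cT$ with $\pi_{P_t}(\cT)\le8k$ whose tree has maximum degree at most three.
\end{lemma}

\begin{proof}
Let $G^*$ be the graph whose vertices are the induced $P_t$'s of $G$, two being adjacent unless they are anticomplete. Replace each bag of an optimal decomposition of $G$ by the set of paths that meet it. This shows that $G^*$ has tree-independence number at most $k$. Compute a decomposition $(T,\{X_s^*\})$ of $G^*$ whose bags have independence number at most $8k$.

Put $v\in V(G)$ into $X_s$ if all the paths through $v$ belong to $X^*_s$. The paths that meet a given vertex or edge form a clique of $G^*$, so they share a bag. The nodes $s$ with $v\in X_s$ form an intersection of subtrees. Hence $(T,\{X_s\})$ is a tree decomposition of $G$. Every path that meets $X_s$ belongs to $X_s^*$, which gives the bound. Finally, reduce the degrees by duplicating bags.
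\end{proof}

We need two excluded structures; for a variant of the second, see~\cite{NR2}.

\begin{lemma}\label{lem:excluded}
For all $k,t$ there are $\ell,h$ such that the following hold whenever $G$ has a tree decomposition $\cT$ with $\pi_{P_t}(\cT)\le k$.
\begin{enumerate}[(i)]
\item Every bag of $\cT$ induces a $P_\ell$-free graph.
\item No induced subgraph of $G$ is a proper subdivision of $K_h$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take $\ell=(k+1)(t+1)$. For (ii), let $J$ be a connected subcubic graph of treewidth at least $(k+1)3^{2t+1}$, and let $h=|V(J)|$. An induced proper subdivision of $K_h$ contains an induced subdivision $J'$ of $J$. Some bag contains more than $\tw(J)$ vertices of $J'$. Balls of radius $2t$ in $J'$ have at most $3^{2t+1}$ vertices, so $k+1$ of these bag vertices are at pairwise distance more than $2t$ in $J'$. From each of them take the first $t$ vertices of a shortest path in $J'$ to another one. These are $k+1$ pairwise anticomplete induced $P_t$'s that meet one bag, a contradiction.
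\end{proof}

\paragraph{Types.}
We use the following standard consequence of the theorems of Courcelle~\cite{Courcelle} and Bodlaender~\cite{Bodlaender}. It is the finiteness and compositionality of \cmso{} types of boundaried graphs, as presented in~\cite{Lima}.

\begin{proposition}\label{prop:types}
Fix integers $r,c$ and a \cmso{} sentence $\varphi$. There are a finite set of \emph{types} and a polynomial-time algorithm that, given a graph $G$ and disjoint sets $S,X\subseteq V(G)$ with $|S|\le c$, either reports that $\tw(G[S\cup X])>r$ or, if this is not the case, assigns to $X$ a \emph{type over $S$}. If $X$ and $X'$ have the same type over $S$, and $X''\subseteq V(G)\setminus S$ is anticomplete to $X\cup X'$, then
\[G[S\cup X\cup X'']\models\varphi\quad\Longleftrightarrow\quad G[S\cup X'\cup X'']\models\varphi.\]
\end{proposition}

\section{Solving \texorpdfstring{$(r,\psi)$}{(r,psi)}-MWIS}\label{sec:algo}

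Fix $k,t,r$. In this section and the next, a \emph{frame} is a non-null graph $G$ with a linear order on $V(G)$ and a tree decomposition $\cT$, such that $\pi_{P_t}(\cT)\le k$ and the tree has maximum degree at most three. A set $F\subseteq V(G)$ is \emph{sparse} if $\tw(G[F])\le r$.

Let $\cD_0$ consist of the singletons, the bags, and the initial segments of the order, including $\emptyset$ and $V(G)$. Let
\[\cD_{c+1}=\{A\cup B,\ A\setminus B,\ N(A)\ :\ A,B\in\cD_c\}.\]
For fixed $c$, the family $\cD_c$ can be listed in polynomial time.

For $F,Z\subseteq V(G)$, the \emph{price} $\pr_F(Z)$ is the least total cost of a cover of $Z$ by
\begin{itemize}
\item singletons, at cost $1$ each, and
\item sets $D\in\cD_c$ with $D\cap F=\emptyset$, at cost $c+1$ each, for any $c\ge0$.
\end{itemize}
The price is monotone and subadditive. Taking the union of a cover shows that
\begin{equation}\label{eq:container}
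\pr_F(Z)\le\kappa\quad\Longrightarrow\quad Z\subseteq D\text{ for some }D\in\cD_{2\kappa}\text{ with }|D\cap F|\le\kappa.
\end{equation}

A family $\cW$ of subsets of $V(G)$ is \emph{$(F,\kappa)$-closed} if it is closed under taking subsets and obeys the following rule.
\begin{description}
\item[$(\star)$] If $C,Z\subseteq V(G)$, $\pr_F(N(C)\cup Z)\le\kappa$, and all components of $G[C\setminus Z]$ are in $\cW$, then $C\in\cW$.
\end{description}
In particular, $\emptyset\in\cW$. One should think of $\cW$ as the sets on which the algorithm has found the solution. The theorem follows from a structural lemma and an algorithmic one.

\begin{lemma}\label{lem:structure}
There is $\kappa=\kappa(k,t,r)$ such that, for every frame $G$ and every sparse set $F$, every $(F,\kappa)$-closed family contains $V(G)$.
\end{lemma}

\begin{lemma}\label{lem:dp}
Fix $\kappa$ and $\psi$. There is a polynomial-time algorithm that solves $(r,\psi)$-\MWIS{} on every frame in which, for every sparse $F$, every $(F,\kappa)$-closed family contains $V(G)$.
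\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute the decomposition of Lemma~\ref{lem:approx} and order the vertices arbitrarily. This is a frame with $8k$ in place of $k$. Apply Lemma~\ref{lem:dp} with the constant from Lemma~\ref{lem:structure}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:structure}}

For $y\notin C$, let $\depth_C(y)$ be the largest $d\ge0$ for which there is an induced path $yv_1\dots v_d$ with all $v_i\in C$. We can now state our two tools. Both are proved in Section~\ref{sec:tools}.

\begin{lemma}\label{lem:hit}
For all $b,m$ there is $K=K(k,t,r,b,m)$ with the following property. Let $G$ be a frame, $F$ a sparse set, and $\cP$ a family of nonempty vertex sets of size at most $b$. Then $\cP$ has $m$ pairwise anticomplete members, or some set $Z$ with $\pr_F(Z)\le K$ meets every member of $\cP$.
\end{lemma}

\begin{lemma}\label{lem:sep}
There is $K=K(k,t,r)$ with the following property. Let $G$ be a frame, $F$ a sparse set, and $C,Y$ disjoint vertex sets such that $\pr_F(Y)>K$ and $\depth_C(y)\le t$ for all $y\in Y$. Then there are distinct $y,y'\in Y$ and a set $Z$ with $\pr_F(Z)\le K$ such that no component of $G[C\setminus Z]$ is adjacent to both $y$ and $y'$.
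\end{lemma}

Let $K\ge1$ be large enough for Lemma~\ref{lem:sep}, and for Lemma~\ref{lem:hit} with $b=t$ and $m=k+1$. Put
\[\lambda=(2t+1)K\qquad\text{and}\qquad\kappa=2\lambda+K.\]
All prices below refer to $F$. For each node $s$, Lemma~\ref{lem:hit} gives a set $D_s$ of price at most $K$ that hits every induced $P_t$ meeting $X_s$.

\paragraph{Removing one bag.}
A nonempty connected set $C\subseteq V(G)\setminus D_s$ is \emph{$s$-tame} if there are sets $Y_1,\dots,Y_t\subseteq N(C)$ that cover $N(C)\setminus D_s$ and satisfy
\[\pr_F(Y_j)\le2K\qquad\text{and}\qquad\depth_C(y)\le j\text{ for all }y\in Y_j.\]
The components of $G-D_s$ are $s$-tame. Every $s$-tame set $C$ has $\pr_F(N(C))\le\lambda$.

\begin{claim}\label{clm:tame}
If an $s$-tame set $C$ meets $X_s$, then there is a nonempty $Z\subseteq C$ of price at most $K$ such that all components of $G[C\setminus Z]$ are $s$-tame.
\end{claim}

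\begin{claimproof}
Depths do not increase when $C$ shrinks. So in each new component $C'$ we keep the sets $Y_j\cap N(C')$, and we only have to place the vertices of $Z\cap N(C')$.

Suppose first that every $Y_j$ has price at most $K$. Take $v\in C\cap X_s$ and $Z=\{v\}$. No induced $P_t$ in $G-D_s$ starts at $v$, so $v$ has depth less than $t$ in every new component. We add $v$ to $Y_t$.

Otherwise, let $j$ be the least index with $\pr_F(Y_j)>K$. Apply Lemma~\ref{lem:sep} to $C$ and $Y_j$ to obtain $y,y'$ and $Z$. Shrink $Z$ to an inclusion-wise minimal set with the stated property. Then $Z\subseteq C$, and $Z\neq\emptyset$ because $C$ is connected and adjacent to both $y$ and $y'$.

Let $v\in Z$ and let $C'$ be a component of $G[C\setminus Z]$. By symmetry, $C'$ is not adjacent to $y$. By the minimality of $Z$, there is a path from $y$ to $v$ with interior in $C\setminus Z$. Let $P$ be a shortest one. Its interior is empty or lies in a component adjacent to $y$, so $P-v$ is anticomplete to $C'$. Hence every induced path from $v$ into $C'$ extends $P$ to an induced path. This gives $\depth_{C'}(v)\le\depth_C(y)-1\le j-1$.

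If $j=1$, then $Z\cap N(C')=\emptyset$. If $j>1$, we add $Z\cap N(C')$ to $Y_{j-1}$, whose price was at most $K$ by the choice of $j$.
\end{claimproof}

\paragraph{Moving along the decomposition.}
Root $T$ arbitrarily, and let $\cW$ be $(F,\kappa)$-closed.

\begin{claim}\label{clm:subtree}
For every node $s$, every set $C\subseteq V_s$ with $\pr_F(N(C))\le\lambda$ belongs to $\cW$.
\end{claim}

\begin{claimproof}
Assume that the claim holds for all children of $s$. We first show, by induction on $|B|$, that $B\cap C\in\cW$ for every $s$-tame set $B$. We may assume that $B\cap C\neq\emptyset$.

If $B\cap X_s=\emptyset$, then $B\subseteq V_{s'}$ for a child $s'$ of $s$, since $B$ is connected and meets $V_s$. The claim for $s'$ gives $B\in\cW$, and so $B\cap C\in\cW$.

If $B$ meets $X_s$, take $Z$ from Claim~\ref{clm:tame}. Every component of $G[(B\cap C)\setminus Z]$ lies in $B'\cap C$ for a smaller $s$-tame set $B'$, and thus belongs to $\cW$. Moreover, $N(B\cap C)\cup Z\subseteq N(B)\cup N(C)\cup Z$ has price at most $\kappa$. Hence $B\cap C\in\cW$ by $(\star)$.

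Now every component of $G[C\setminus D_s]$ lies in $B\cap C$ for a component $B$ of $G-D_s$. So $(\star)$ with $Z=D_s$ yields $C\in\cW$.
\end{claimproof}

Claim~\ref{clm:subtree} for the root and $C=V(G)$ proves Lemma~\ref{lem:structure}.

\subsection{Proof of Lemma~\ref{lem:dp}}

Let $\varphi$ be the conjunction of $\psi$ and a \cmso{} sentence saying that the treewidth is at most $r$; the latter excludes finitely many minors. Types refer to Proposition~\ref{prop:types} with $c=2\kappa$. A set $X$ is \emph{better} than $X'$ if it is heavier, or if the weights are equal and the first vertex of $X\triangle X'$ lies in $X$. This is a linear order, and it is preserved when a set disjoint from both is added to both.

\paragraph{Filling the table.}
Put $\cD=\cD_{2\kappa}$. A \emph{block} is a pair $(D,C)$ with $D\in\cD$ and $C$ a component of $G-D$, or the pair $(\emptyset,V(G))$. For every block and every $S\subseteq D$ with $|S|\le\kappa$, we keep a list $\Tab[D,C,S]$ of subsets of $C$. It is initially empty. For each type over $S$, it retains the best set of that type offered so far. Sets without a type are discarded.

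An \emph{update} of $\Tab[D,C,S]$ is specified by $D'\in\cD$ and $S'\subseteq C\cap D'$ with $|S'|\le\kappa$. Let $C_1,\dots,C_m$ be the components of $G[C\setminus D']$, and let $\cL_0=\{\emptyset\}$. For $i=1,\dots,m$, form all sets
\[X\cup(X'\cap C_i),\qquad\text{where $X\in\cL_{i-1}$ and $X'$ is stored anywhere in the table.}\]
Let $\cL_i$ contain the best of these sets of each type over $S\cup S'$. Finally, offer $X\cup S'$ to $\Tab[D,C,S]$ for every $X\in\cL_m$.

A \emph{round} performs all updates of all lists. The number of rounds is one more than the number of blocks. We return the best set $X\in\Tab[\emptyset,V(G),\emptyset]$ with $G[X]\models\varphi$, which we test by Courcelle's theorem. If there is none, we report that no solution exists.

\paragraph{Running time.}
There are polynomially many blocks, lists, and updates, and every list has constant length. So the algorithm runs in polynomial time.

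\paragraph{Correctness.}
Any returned set is feasible. Suppose that a feasible set exists, and let $F$ be the best one.

\begin{claim}\label{clm:exchange}
Let $S\subseteq F$ with $|S|\le2\kappa$, and let $A\subseteq V(G)\setminus S$ satisfy $N(A)\cap F\subseteq S$. Then $F\cap A$ is the best subset of $A$ of its type over $S$.
\end{claim}

\begin{claimproof}
The set $F\setminus(A\cup S)$ is anticomplete to $A$. If $X\subseteq A$ were a better set of the same type, then $(F\setminus A)\cup X$ would be feasible by Proposition~\ref{prop:types}, and better than $F$.
\end{claimproof}

Call $D\in\cD$, and each block $(D,C)$, \emph{valid} if $|D\cap F|\le\kappa$. A valid block is \emph{settled} if $F\cap C\in\Tab[D,C,F\cap D]$. By Claim~\ref{clm:exchange}, the block becomes settled once $F\cap C$ is offered to this list, and it stays settled.

\begin{claim}\label{clm:update}
Let $(D,C)$ and $D'$ be valid. If $(D',C')$ is settled for every component $C'$ of $G-D'$ that meets $C$, then $(D,C)$ is settled after the next round.
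\end{claim}

\begin{claimproof}
Consider the update with $S=F\cap D$ and $S'=F\cap C\cap D'$, and put $A_i=C_1\cup\dots\cup C_i$. Each $C_i$ lies in a component $C'$ of $G-D'$, and $F\cap C'$ is stored. So if $F\cap A_{i-1}\in\cL_{i-1}$, then the set $F\cap A_i$ is formed. Since $N(A_i)\subseteq D\cup(C\cap D')$, Claim~\ref{clm:exchange} shows that it is kept in $\cL_i$. Thus $(F\cap A_m)\cup S'=F\cap C$ is offered.
\end{claimproof}

Some round settles no new block. Consider the table at the start of that round. Let $\cW$ be the family of sets $A$ such that every valid block $(D,C)$ with $C\subseteq A$ is settled. It is closed under subsets.

To check $(\star)$, suppose that $\pr_F(N(A)\cup Z)\le\kappa$ and that all components of $G[A\setminus Z]$ are in $\cW$. By~\eqref{eq:container}, some valid $D'$ contains $N(A)\cup Z$. Every component $C'$ of $G-D'$ that meets $A$ lies in a component of $G[A\setminus Z]$, so $(D',C')$ is settled. By Claim~\ref{clm:update} and the choice of the round, $A\in\cW$.

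Hence $\cW$ is $(F,\kappa)$-closed, and $V(G)\in\cW$. The block $(\emptyset,V(G))$ is therefore settled, and the algorithm returns $F$. This proves Lemma~\ref{lem:dp}.

\section{Cheap hitting sets and separators}\label{sec:tools}

It remains to prove Lemmas~\ref{lem:hit} and~\ref{lem:sep}. To avoid a long hierarchy of constants, we work with a sequence of potential counterexamples.

\subsection{Large and small sets}

Fix frames $G_1,G_2,\dots$, sparse sets $F_n\subseteq V(G_n)$, and a nonprincipal ultrafilter on the indices $n$. ``Almost all $n$'' refers to this ultrafilter.

A vertex, set, family, or number now means a sequence of such objects, one for each $G_n$. We drop the index and write $G$, $V$, and $F$. Constructions are performed separately for each $n$, and a statement about the $n$-th terms is said to hold if it holds for almost all $n$. A \emph{constant} does not depend on $n$. A number is \emph{bounded} if it is at most some constant; otherwise it exceeds every constant. A set is \emph{definable} if it belongs to $\cD_c$ for some constant $c$. Definable sets are closed under Boolean operations and under $N(\cdot)$.

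We use three standard facts without comment. If for each $n$ one of constantly many alternatives holds, then one of them holds for almost all $n$. If a statement about the $n$-th terms holds for every choice of constantly many vertices, then for almost all $n$ it holds for all such choices in $G_n$. If a function is bounded at every vertex of a set, then its maximum on that set is bounded. For the last two facts, choose the worst vertices in each $G_n$.

A \emph{submeasure} $\rho$ is a monotone subadditive set function with $\rho(\emptyset)=0$ and value at most $1$ on singletons. A set $Z$ is \emph{small} if $\rho(Z)$ is bounded, and \emph{large} otherwise. We write $\rho$-small and $\rho$-large when needed. A submeasure on $V$ is \emph{adapted to} a set $S$ if every definable set disjoint from $S$ is small. In that case every definable set with boundedly many vertices of $S$ is small as well.

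The price $\pr_S$ is adapted to $S$. Moreover, a $\pr_S$-small set disjoint from $S$ lies in a definable set disjoint from $S$.

A large set is \emph{coherent} if it has no two anticomplete large subsets. Let $A$ and $B$ be sets, measured by submeasures $\rho$ and $\sigma$, respectively. We say that
\begin{itemize}
\item $A$ is \emph{light to} $B$ if $B\cap N(a)$ is small for every $a\in A$;
\item $A$ is \emph{dense to} $B$ if both are large and no large $A'\subseteq A$ is light to a large $B'\subseteq B$.
\end{itemize}
All three properties are inherited by large subsets.

\begin{observation}\label{obs:basic}
\begin{enumerate}[(a)]
\item A large set can be partitioned into any constant number of large sets.
\item If $A$ is dense to $B$, then there is a large $A'\subseteq A$ such that $B\cap N(a)$ is large for every $a\in A'$.
\end{enumerate}
\end{observation}

\begin{proof}
For (a), add vertices one at a time until half of the measure is reached. Both this set and the remainder are large; repeat.

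For (b), put $d(a)=\sigma(B\cap N(a))$. Let $\theta$ be the largest value of $d$ for which $A'=\{a\in A:d(a)\ge\theta\}$ has measure at least $\rho(A)/2$. Then $\{a\in A:d(a)\le\theta\}$ also has measure at least $\rho(A)/2$. This set is not light to $B$, so $\theta$ is unbounded.
\end{proof}

The proof of (b) applies equally with non-neighbors in place of neighbors, in both the hypothesis and the conclusion.

Take $\ell$ and $h$ from Lemma~\ref{lem:excluded}, and put $q=r+1$. As $F$ is sparse, it has a partition into $q$ independent \emph{color classes}, and $G[F]$ has no $K_{q,q}$ subgraph.

\begin{observation}\label{obs:pairs}
There is a constant $h'$ for which no independent set $A$ of size $h'$ has the following property: every pair of vertices of $A$ equals $N(x)\cap A$ for some $x\in F$.
\end{observation}

\begin{proof}
Color each pair by the color class of its vertex $x$. For large $h'$, Ramsey's theorem gives $h$ vertices all of whose pairs have the same color. With their vertices $x$, they induce a proper subdivision of $K_h$.
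\end{proof}

\subsection{Common neighbors force a coherent set}

\begin{lemma}\label{lem:common}
Let $Y$ be a large set with no coherent subset, and let $L\subseteq F$ be light to $Y$. For every constant $p$, there are $p$ pairwise non-adjacent vertices in $Y$ no two of which have a common neighbor in $L$.
\end{lemma}

\begin{proof}
Let $g$ be a constant such that every $g$-vertex graph has an independent set of size $p$ or a clique of size $h'$. Put $\varepsilon=g^{-3}$, and choose a constant $d$ with
\[(\varepsilon/4)\,2^{\varepsilon d/4}>(d+1)^{qh}.\]
Repeated splitting gives $g2^d$ pairwise anticomplete large subsets of $Y$, which we call parts. Since $L$ is light to $Y$, for almost all $n$ no part is covered by the neighborhoods of $d$ vertices of $L$. We work in one such graph $G_n$.

Divide the parts into $g$ groups of $2^d$ parts each. By the minimax theorem, the union $A$ of each group admits one of the following:
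\begin{enumerate}[(1)]
\item a probability distribution $\nu$ on $A$ with $\nu(N(x))\le\varepsilon$ for all $x\in L$;
\item a probability distribution $\mu$ on $L$ with $\mu(N(y))\ge\varepsilon$ for all $y\in A$.
\end{enumerate}

Suppose that some group admits (2). Index its parts by the sets $S\subseteq[d]$, and sample $x_1,\dots,x_d$ independently from $\mu$. Let $y_S$ be the first vertex of part $S$ that is adjacent to no $x_i$ with $i\in S$. Let $T_S=\{i:x_i\in N(y_S)\}$, so that $T_S\cap S=\emptyset$. For $i\notin S$, the vertex $y_S$ is independent of $x_i$, and thus $i\in T_S$ with probability at least $\varepsilon$.

Fix an outcome in which the average of $|T_S|$ over all $S$ is at least $\varepsilon d/2$. Then $|T_S|\ge\varepsilon d/4$ for at least an $\varepsilon/4$ fraction of the sets $S$. A fixed set of this size is disjoint from at most a $2^{-\varepsilon d/4}$ fraction of the sets $S$. So there are more than $(d+1)^{qh}$ distinct sets $T_S$. By the Sauer--Shelah lemma, they shatter a set of $qh$ indices. The corresponding vertices $x_i$ are distinct, and $h$ of them lie in one color class. For every pair of these $h$ vertices, some $y_S$ is adjacent to that pair and to none of the others. The vertices $y_S$ are pairwise non-adjacent, so we have an induced proper subdivision of $K_h$. This contradicts Lemma~\ref{lem:excluded}.

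Thus every group admits (1). Sample $y_1,\dots,y_g$ independently, one from each group. They are pairwise non-adjacent. If $y_i$ and $y_j$ have a common neighbor in $L$, let $x_{ij}$ be the first one. For $l\notin\{i,j\}$, the probability that $x_{ij}$ exists and is adjacent to $y_l$ is at most $\varepsilon$. There are fewer than $g^3$ such events, so in some outcome none occurs. By Observation~\ref{obs:pairs}, no $h'$ of the vertices $y_i$ then pairwise have common neighbors in $L$. The choice of $g$ gives the required $p$ vertices.
\end{proof}

\subsection{There is no coherent set}

We will build induced paths from layers as follows.

\begin{observation}\label{obs:layers}
Let $R_1,Q_1$ be disjoint sets. Suppose that for each $j<\ell$ we have
\[W_j\subseteq R_j,\qquad R_{j+1}\subseteq Q_j\cap N(W_j),\qquad Q_{j+1}\subseteq Q_j\setminus N(W_j),\]
and that $R_\ell\ne\emptyset$. Then $R_1\cup Q_1$ contains an induced $P_\ell$.
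\end{observation}

\begin{proof}
Take $v_\ell\in R_\ell$. For $j=\ell-1,\dots,1$, take a neighbor $v_j\in W_j$ of $v_{j+1}$. For $i\ge j+2$, the vertex $v_i$ lies in $Q_{j+1}$, which is anticomplete to $W_j$.
\end{proof}

\begin{lemma}\label{lem:dense}
Let $Y$ be coherent, with $G[Y]$ being $P_\ell$-free. For every constant $m$, there are $m$ disjoint large subsets of $Y$, each dense to all the others.
\end{lemma}

\begin{proof}
Partition $Y$ into a sufficiently large constant number of large parts. For each ordered pair of parts in turn, if the first is not dense to the second, shrink both to large subsets so that the first is light to the second. By Ramsey's theorem, we obtain parts $Y_1,\dots,Y_M$ with $M\ge\max(m,2\ell)$ such that all pairs $i<j$ behave alike. If they are dense in both directions, we are done. We rule out the other two cases.

\smallskip\noindent\emph{Case 1. All pairs are light in both directions.}
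Let $R_1$ be one part and $Q_1$ the union of the others. Suppose that $R_j$ is a large subset of one part, and that $Q_j$ is a union of large subsets $Y_i'$ of the parts not used so far. By coherence, each $Y_i'\setminus N(R_j)$ is small. Let $W_j\subseteq R_j$ be inclusion-wise minimal such that $\rho(Y_i'\cap N(W_j))\ge\rho(Y_i')/2$ for some $i$. Put $R_{j+1}=Y_i'\cap N(W_j)$ for this $i$. By minimality and lightness, $Y_{i'}'\setminus N(W_j)$ is large for every other unused $i'$. Let $Q_{j+1}$ be the union of these sets. Observation~\ref{obs:layers} now gives an induced $P_\ell$.

\smallskip\noindent\emph{Case 2. All pairs are dense in one direction and light in the other.}
After reversing the indices if necessary, $Y_i$ is dense to $Y_j$ for $j<i$ and light to $Y_j$ for $j>i$. We choose vertices $v_i\in Y_i$ in the order
\[2,\ 4,\ 1,\ 6,\ 3,\ 8,\ 5,\ \dots,\ 2\ell,\ 2\ell-3,\ 2\ell-1.\]
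By Observation~\ref{obs:basic}(b), we can choose $v_i$ with a large neighborhood in every unused $Y_j$ with $j<i$. Replace each such $Y_j$ by $Y_j\cap N(v_i)$, and each unused $Y_j$ with $j>i$ by $Y_j\setminus N(v_i)$. All of them remain large. In the end, two chosen vertices are adjacent exactly when the one with the larger index was chosen first. So $v_2v_1v_4v_3\dots v_{2\ell}v_{2\ell-1}$ is an induced path.
\end{proof}

The next lemma is the main step. It is the place where we use that large definable sets must meet the solution.

\begin{lemma}\label{lem:step}
Let $I$ be an independent set and let $\rho$ be adapted to $I$. Let $U$ be a definable set with $G[U]$ being $P_\ell$-free, and let $Y\subseteq U$ be coherent for $\rho$. Then there are $y\in Y$ and a $\pr_I$-large set $C\subseteq U\setminus N[y]$ such that any two vertices of $C\cup\{y\}$ have a common neighbor in $I\cap U$.
\end{lemma}

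\begin{proof}
Suppose not. Large and small refer to $\rho$ unless stated otherwise. For $x\in I$, the set $N(x)$ is definable and disjoint from $I$, so it is small.

An \emph{$m$-position} is a pair $(R,Q)$ of disjoint definable subsets of $U$ for which there are disjoint large sets $Y_0\subseteq Y\cap R$ and $Y_1,\dots,Y_m\subseteq Y\cap Q$, each dense to all the others.

An $m$-position exists for every constant $m$. Indeed, take $m+1$ sets from Lemma~\ref{lem:dense}. Let $R$ be the shortest initial segment of $U$ whose intersection with one of them has at least half of that set's measure. Each of the others keeps a large part in $Q=U\setminus R$.

\begin{claim}\label{clm:advance}
For every $3m$-position $(R,Q)$ with $m\ge1$, there is $W\subseteq R$ such that $(Q\cap N(W),\,Q\setminus N(W))$ is an $m$-position.
\end{claim}

\begin{claimproof}
Let $Y_0,\dots,Y_{3m}$ witness the position. It suffices to find a definable $W\subseteq R$ such that $Y_i\cap N(W)$ is large for one $i\in[3m]$, and $Y_j\setminus N(W)$ is large for $m$ other indices $j\in[3m]$.

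By Observation~\ref{obs:basic}(b), there is a large $Z\subseteq Y_1$ all of whose vertices have a large neighborhood in each of $Y_0,Y_2,\dots,Y_{3m}$. For $z\in Z$, the set $N(z)\cap R$ is definable and large, so it meets $I$. Choose $y\in Z$ with the fewest neighbors in $I\cap R$, and let $x$ be one of them. A vertex of $Z\setminus N(x)$ has at least as many neighbors in $I\cap R$ as $y$ has, but misses $x$. Therefore
\begin{equation}\label{eq:dominate}
\text{every vertex of the large set $Z\setminus N(x)$ has a neighbor in $(I\cap R)\setminus N(y)$.}
\end{equation}
Define
\[C=\{w\in R\setminus N(y)\ :\ \rho(Y_i\cap N(w))\ge\rho(Y_i)/2\text{ for some }i\in[3m]\}.\]
Vertices of $I$ have small neighborhoods, so $C\cap I=\emptyset$.

If some $w\in C$ has $Y_j\setminus N(w)$ large for more than $m$ indices $j\in[3m]$, then $W=\{w\}$ works. So assume that for every $w\in C$, the set $Y_j\setminus N(w)$ is small for at least $2m$ indices $j\in[3m]$. Any two vertices of $C$ share such an index. Each vertex of $C$ also has such an index $j\ne1$, and for this index $Y_j\cap N(y)$ is large. Hence any two vertices of $C\cup\{y\}$ have a large common neighborhood in $U$. That neighborhood is definable, so it meets $I$.

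As we supposed that the lemma fails, $C$ is $\pr_I$-small. Thus $C\subseteq D$ for a definable set $D$ disjoint from $I$. Put $W_0=R\setminus(N(y)\cup D)$. By~\eqref{eq:dominate}, we have $Z\setminus N(x)\subseteq N(W_0)$. The number
\[\theta=\tfrac14\min\{\rho(Z\setminus N(x)),\,\rho(Y_1),\dots,\rho(Y_{3m})\}\]
is unbounded. Let $W$ be the shortest initial segment of $W_0$ with $\rho(Y_i\cap N(W))\ge\theta$ for some $i\in[3m]$. It is definable. Its last vertex is not in $C$, so for every $j\in[3m]$,
\[\rho(Y_j\cap N(W))<\theta+\tfrac12\rho(Y_j)\le\tfrac34\rho(Y_j).\]
Thus every $Y_j\setminus N(W)$ is large, as required.
\end{claimproof}

Start from a $3^\ell$-position and apply Claim~\ref{clm:advance} $\ell-1$ times. By Observation~\ref{obs:layers}, $U$ contains an induced $P_\ell$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:nocoherent}
If $\rho$ is adapted to $F$, then no set is coherent for $\rho$.
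\end{lemma}

\begin{proof}
Suppose that $Y$ is coherent. We first pass to a single bag. For an edge $ss'$ of $T$, let $V_{s,s'}$ be the union of the bags on the side of $s'$, minus $X_s\cap X_{s'}$. The sets $V_{s,s'}$ and $V_{s',s}$ are anticomplete. Orient every edge towards a side whose intersection with $Y$ has the larger measure, and let $s$ be a sink. By coherence, $Y\cap V_{s,s'}$ is small for each of the at most three neighbors $s'$ of $s$. So $Y\cap X_s$ is large, and we may assume that $Y\subseteq X_s$.

Next we pass to a single color class. Go through the $q$ classes in turn. If some definable set $D$ avoids the current class and $Y\cap D$ is large, replace $Y$ by $Y\cap D$. This cannot succeed for all classes, as $Y$ would then lie in a definable set disjoint from $F$. Stop at the first class $I$ for which it fails. The submeasure $\rho_1(Z)=\rho(Z\cap Y)$ is adapted to $I$, and $Y$ is coherent for it.

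Put $U_1=X_s$, $Y_1=Y$, and $\rho_j=\pr_I$ for $j\ge2$. Suppose that $U_j\subseteq X_s$ is definable and that $Y_j\subseteq U_j$ is coherent for $\rho_j$. Lemma~\ref{lem:step} gives a vertex $y_j\in Y_j$ and a $\pr_I$-large set $C_j$ inside $U_{j+1}=U_j\setminus N[y_j]$. If $j\ge2$, our construction will ensure that $Y_j\subseteq C_{j-1}$. So we can choose a common neighbor $x_{j-1}\in I\cap U_{j-1}$ of $y_{j-1}$ and $y_j$.

Every vertex of $I$ has a $\pr_I$-small neighborhood. Hence $C_j\setminus(N(x_1)\cup\dots\cup N(x_{j-1}))$ is $\pr_I$-large, and $I$ is light to it. Any two of its vertices have a common neighbor in $I$. By Lemma~\ref{lem:common} with $L=I$ and $p=2$, it has a coherent subset. Call this subset $Y_{j+1}$ and continue.

We claim that $y_1x_1y_2x_2\dots y_\ell$ is an induced path. The vertices $x_j$ lie in $I$, so they are pairwise non-adjacent. For $i>j$, both $y_i$ and $x_i$ lie in $U_{j+1}$, and so avoid $N[y_j]$. For $i\ge j+2$, the vertex $y_i$ lies in $Y_i$, and so avoids $N(x_j)$. This proves the claim. The path lies in $X_s$, contrary to Lemma~\ref{lem:excluded}.
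\end{proof}

\subsection{Anticomplete representatives}

\begin{corollary}\label{cor:scattered}
Let $\rho$ be adapted to $F$ and let $Y$ be large. For every constant $p$, there are $p$ pairwise non-adjacent vertices in $Y$ any two of which have fewer than $q$ common neighbors in $F$.
\end{corollary}

\begin{proof}
As long as some $x\in F$ that was not chosen before has $Y\cap N(x)$ large, choose it and replace $Y$ by $Y\cap N(x)$. The common neighborhood of $q$ vertices of $F$ is definable and has fewer than $q$ vertices of $F$, so it is small. Thus fewer than $q$ vertices are chosen. The set $L$ of the other vertices of $F$ is light to the final $Y$. Apply Lemmas~\ref{lem:nocoherent} and~\ref{lem:common}.
\end{proof}

\begin{lemma}\label{lem:pair}
Let $\rho$ and $\sigma$ be adapted to $F$. Then no $\rho$-large set $A$ is dense to a $\sigma$-large set $B$.
\end{lemma}

\begin{proof}
Suppose that $A$ is dense to $B$. Assume first that there are large $A'\subseteq A$ and $B'\subseteq B$ such that $B'\setminus N(a)$ is small for all $a\in A'$. The common neighborhood of any two vertices of $A'$ is then definable and $\sigma$-large, so it has unboundedly many vertices of $F$. This contradicts Corollary~\ref{cor:scattered}.

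Hence Observation~\ref{obs:basic}(b) applies to all large subsets of $A$ and $B$, both for neighbors and for non-neighbors. By Lemma~\ref{lem:nocoherent}, $A$ has pairwise anticomplete large subsets $A_1,\dots,A_{h'}$. We choose $a_i\in A_i$ in turn, so that the neighborhoods of $a_1,\dots,a_i$ divide $B$ into $2^i$ large cells. To find $a_i$, shrink $A_i$ twice for each current cell, once for neighbors and once for non-neighbors.

For $i<j$, the set of vertices whose neighborhood in $\{a_1,\dots,a_{h'}\}$ is exactly $\{a_i,a_j\}$ is definable and contains a cell. So it meets $F$. This contradicts Observation~\ref{obs:pairs}.
\end{proof}

For a family $\cP$ of nonempty vertex sets, let $\tau(\cP)$ be the least value of $\pr_F(Z)$ over sets $Z$ that meet all its members. This is a submeasure on families, so we may speak of large families.

\begin{lemma}\label{lem:representatives}
Let $b,m$ be constants, and let $\cP_1,\dots,\cP_m$ be large families of nonempty sets of size at most $b$. Then there are pairwise anticomplete sets $S_i\in\cP_i$, for $i\in[m]$.
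\end{lemma}

\begin{proof}
List the vertices of every member $S$ as $S(1),\dots,S(b)$, with repetitions if needed. For each $i<j$ and $a,a'\in[b]$ in turn, do the following. Define
\[\rho(Z)=\tau(\{S\in\cP_i:S(a)\in Z\}),\qquad\sigma(Z)=\tau(\{S\in\cP_j:S(a')\in Z\}).\]
These submeasures are at most $\pr_F$, so they are adapted to $F$. The set $V$ is large for both. By Lemma~\ref{lem:pair}, some $\rho$-large $A$ is light to some $\sigma$-large $B$. Keep only the members of $\cP_i$ with $S(a)\in A$, and the members of $\cP_j$ with $S(a')\in B$. Both families remain large.

Now let $i<j$ and $S\in\cP_i$. By construction, the members of $\cP_j$ that are joined to $S$ by an edge form a small family. So do those that meet $S$, as $|S|\le b$. We can therefore choose $S_1,\dots,S_m$ greedily.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:hit} and~\ref{lem:sep}}

\begin{proof}[Proof of Lemma~\ref{lem:hit}]
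Suppose that no $K$ works. For each $n$, let $(G_n,F_n,\cP_n)$ be a counterexample for $K=n$. The resulting family $\cP$ is large. By Lemma~\ref{lem:representatives} applied to $m$ copies of it, $\cP_n$ has $m$ pairwise anticomplete members for almost all $n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sep}]
Again take a counterexample $(G_n,F_n,C_n,Y_n)$ for each $K=n$. Then $Y$ is $\pr_F$-large. Fix a constant $p>th^3$, and take $y_1,\dots,y_p\in Y$ from Corollary~\ref{cor:scattered}. Let $D$ be the set of vertices adjacent to at least two of them. It is definable and has boundedly many vertices of $F$, so it is small.

For $i<j$, let $\cP_{ij}$ consist of the interiors of the induced $y_i$--$y_j$ paths whose interior lies in $C$. These sets are nonempty, and they have at most $t$ vertices because $\depth_C(y_i)\le t$. If $Z$ meets all of them, then no component of $G[C\setminus Z]$ is adjacent to both $y_i$ and $y_j$. Thus $\cP_{ij}$ is large. It stays large when we discard the members that meet $D$. By Lemma~\ref{lem:representatives}, there are pairwise anticomplete sets $S_{ij}\in\cP_{ij}$ that avoid $D$.

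Call a triple $(i,j,l)$ \emph{bad} if $i<j$, $l\notin\{i,j\}$, and $S_{ij}$ is adjacent to $y_l$. Each vertex of $S_{ij}$ has at most one neighbor among $y_1,\dots,y_p$, so there are at most $tp^2$ bad triples. A uniformly random $h$-element subset of $[p]$ contains at most $tp^2(h/p)^3<1$ bad triples in expectation. Take a subset with none. Its vertices $y_i$ and sets $S_{ij}$ induce a proper subdivision of $K_h$, contrary to Lemma~\ref{lem:excluded}.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Algorithmic consequences}\label{sec:conseq}

\begin{proof}[Proof of Corollary~\ref{cor:dichotomy}]
Suppose that $\cH$ contains a linear forest $H$ on $a$ vertices. The path $P_{2a}$ has an induced copy of $H$ that contains its first vertex. An induced $P_{4a}$ through a vertex $v$ has a subpath on $2a$ vertices that starts at $v$. Hence every induced $P_{4a}$ that meets a bag contains an induced copy of $H$ that meets the same bag. So $\tpi{P_{4a}}(G)\le\tpi{\cH}(G)$, and Theorem~\ref{thm:main} applies.

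Suppose that $\cH=\{H\}$ and $H$ is not a linear forest. Then $H$ contains a cycle or an induced claw. \textsc{Min Feedback Vertex Set} is $\mathsf{NP}$-hard on graphs of girth at least any fixed constant, and on line graphs; see~\cite{PPR} for both results. It is therefore hard on $H$-free graphs, which satisfy $\tpi{H}(G)=0$.

Finally, suppose that $\cH$ consists of connected graphs and contains no path. Take an instance $G$ from Theorem~\ref{thm:hard} with unit weights. Add a universal vertex $u$ of weight $|V(G)|+1$, and put it in every bag. A family of two or more pairwise anticomplete non-null subgraphs avoids $u$, so $\tpi{\cH}$ remains at most $2$. A maximum-weight induced forest consists of $u$ and a maximum independent set of $G$.
\end{proof}

As in~\cite{Lima,BFK}, the bound on the treewidth of the solution can be replaced by a weaker condition.

\begin{corollary}\label{cor:biclique}
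Fix $a,k,t$ and a \cmso{} sentence $\psi$. Given a weighted graph $G$ with $\tpi{P_t}(G)\le k$, one can find in polynomial time a maximum-weight induced subgraph that satisfies $\psi$ and has no $K_{a,a}$ subgraph, or report that none exists.
\end{corollary}

\begin{proof}
Nikabadi and Rz\k{a}\.zewski~\cite{NR2} proved that graphs with $\tpi{P_t}\le k$ and no induced $K_{a,a}$ have tree-independence number bounded in terms of $a,k,t$. This applies to every feasible solution, since $\tpi{P_t}$ does not increase in induced subgraphs. A feasible solution also has no clique of size $2a$, so Ramsey's theorem bounds its treewidth. Add the exclusion of $K_{a,a}$ to $\psi$ and apply Theorem~\ref{thm:main}.
\end{proof}

This covers, for example, maximum-weight induced planar subgraphs and maximum-weight induced subgraphs of bounded degree.

\section{Conclusion}\label{sec:conclusion}

For tree decompositions, Corollary~\ref{cor:dichotomy} turns the dichotomy of~\cite{NR4} for $(r,\psi)$-\MWIS{} into one between polynomial time and $\mathsf{NP}$-hardness. The quasipolynomial algorithm of~\cite{NR4} also works for \emph{induced $P_t$-packing branchwidth}. That parameter counts pairwise anticomplete induced $P_t$'s that cross a cut of a branch decomposition, and it equals sim-width for $t=2$. We were not able to reach this generality.

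\begin{conjecture}
For all fixed $k,t,r,\psi$, the $(r,\psi)$-\MWIS{} problem is solvable in polynomial time on graphs of induced $P_t$-packing branchwidth at most $k$, with no decomposition given.
\end{conjecture}

The main obstacle for our approach is Lemma~\ref{lem:nocoherent}. Its proof places a large part of a coherent set inside a $P_\ell$-free bag, and a branch decomposition offers no such bag.

It would also be good to have an explicit exponent in Theorem~\ref{thm:main}. For fixed $t$, $r$, and $\psi$, can the running time be made $n^{\Oh(k)}$, as it is for $t=2$?

\end{document}
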